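\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bK}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\title[Integrability, degree growth, and spectrum]{Rational surface maps:\\ Integrability, degree growth, and spectrum}
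\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dang, Grigorchuk and Lyubich gave a sufficient condition for a rational map of the plane to preserve a fibration. We show that their hypothesis on the canonical class can be removed, and that the resulting criterion is necessary and sufficient. We also give a criterion which involves only the degrees of the iterates. For every dominant rational self-map of a complex projective surface, $\deg f^n$ is comparable to $n^k\lambda_1^n$ with $k\in\{0,1,2\}$, and $f$ preserves a unique fibration if $k\neq0$. This extends the theorems of Gizatullin and Diller--Favre to non-invertible maps and proves a conjecture of Silverman for the complex plane. As an application, we bound the rate of convergence to the density of states for Schur renormalization schemes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
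\tableofcontents

\section{Introduction}

A rational self-map of a surface is \emph{integrable} if it is rationally semi-conjugate to a map on a curve. Much of its dynamics then reduces to one variable. Such maps arise in the spectral theory of self-similar groups, where the characteristic polynomials $P_n(\lambda,\mu)$ in consecutive scales are related by a rational map $R$ of the plane, the Schur renormalization transformation.

Dang, Grigorchuk and Lyubich \cite{DGL} used the integrability of $R$ to describe the density of states of the Grigorchuk, Lamplighter and Hanoi groups. They pointed out the lack of a general way to detect an invariant fibration for a non-invertible map, and proved a sufficient condition \cite[Theorem C]{DGL}. It asks for a line bundle $L$ on a blow-up $X$ of $\bP^2$ which satisfies conditions (i)--(iii) below and, in addition, $K_X\cdot L<0$. This last inequality produces the fibration by Riemann--Roch, without help from the dynamics, and it forces the fibres to be rational. Our first result dispenses with it.

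\medskip
\noindent\textbf{Theorem A}. \textit{A dominant rational map $R\colon\bP^2\dra\bP^2$ is integrable if and only if there are a surface $X$ obtained from $\bP^2$ by finitely many blow-ups, an integer $d\geq1$ and a non-trivial line bundle $L$ on $X$ such that:}

\smallskip\noindent{\rm(i)} $L\cdot L=0$;

\smallskip\noindent{\rm(ii)} \textit{$L\cdot C\geq0$ for every curve $C$ on $X$;}

\smallskip\noindent{\rm(iii)} $R^*L\simeq L^{\otimes d}$.
\medskip

The invariant fibration is not always the one predicted by $L$. For non-invertible maps we can describe the exceptions. Call a commutative algebraic group $W$ \emph{special} if it is either a non-split extension of an elliptic curve $E$ by $\Ga$, or an extension of $E$ by $\Gm$ whose class in $\Pic^0(E)$ has infinite order. Such a group is the complement of a divisor $\partial W$, made of one or two sections, in a $\bP^1$-bundle $\overline W$ over $E$. An \emph{affine} map of $W$ is a group endomorphism followed by a translation.

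\medskip
\noindent\textbf{Theorem B}. \textit{Let $f$ be a dominant rational self-map, of topological degree at least $2$, of a smooth complex projective surface $X$. Let $L$ be a nef line bundle on $X$ such that, numerically, $L\neq0$, $L\cdot L=0$ and $f^*L=dL$. Then one of the following holds.}

\smallskip\noindent{\rm(i)} \textit{$L$ is numerically proportional to the fibre of a fibration, and this fibration semi-conjugates $f$ to a map of degree $d$ on a curve.}

\smallskip\noindent{\rm(ii)} \textit{$f$ is birationally conjugate to the map induced on $W/\Gamma$ by an affine map of a special group $W$, where $\Gamma$ is a finite group of affine automorphisms. The class of $L$ lifts to a multiple of $\partial W$, and $f$ preserves the fibration $W/\Gamma\to E/\Gamma$.}
\medskip

Both kinds of special groups give examples on rational surfaces for which (i) fails (Example \ref{ex:special}).

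To apply these theorems one has to find $L$. The next one needs only the degrees of the iterates. We write $\deg f^n$ for the degree with respect to an ample class, $\lambda_1=\lim(\deg f^n)^{1/n}$ for the first dynamical degree, and $\delta$ for the topological degree. One always has $\lambda_1^2\geq\delta$. The notation $u_n\asymp v_n$ means that $u_n/v_n$ stays between two positive constants.

\medskip
\noindent\textbf{Theorem C}. \textit{Let $f$ be a dominant rational self-map of a smooth complex projective surface. Then there is an integer $k=k(f)\in\{0,1,2\}$ such that}
\[
\deg f^n\asymp n^k\lambda_1^n .
\]
\textit{If $k\geq1$, then $\lambda_1$ is an integer, $\delta=\lambda_1^2$, and $f$ preserves a unique fibration. Its fibres have genus at most one, and genus exactly one if $k=2$.}
\medskip

For birational maps this is the theorem of Diller and Favre \cite{DF}, which builds on Gizatullin's \cite{Giz}. For $\lambda_1^2>\delta$, Boucksom, Favre and Jonsson \cite{BFJ} proved that $\deg f^n\asymp\lambda_1^n$. We use both results, so the new case is $\lambda_1^2=\delta>1$. In that case, polynomial maps of $\C^2$ were treated by Favre and Jonsson \cite{FJ11}. For arbitrary maps, the best result we know is Hu's recent bound \cite{Hu}, which on surfaces reads $\deg f^n=O(n^2\lambda_1^n)$. It gives neither a fibration nor an integral exponent.

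\begin{rem}
Silverman \cite[Conjecture 2]{Sil} conjectured that for a dominant rational self-map of $\bP^N$, the infimum of the $\ell\geq0$ with $\deg f^n=O(n^\ell\lambda_1^n)$ is an integer between $0$ and $N$. Theorem C proves this for $N=2$ over $\C$. For $N=3$ the upper bound is known to fail; see the discussion in \cite{Hu}.
\end{rem}

Theorem C has the following spectral consequence.

\medskip
\noindent\textbf{Theorem D}. \textit{Let $R\colon\C^2\dra\C^2$ be a dominant rational map, let $d>\lambda_1(R)$ and $j\geq0$ be integers, and let $Q,P_n$ be polynomials with}
\[
P_{n+1}=Q^{d^{n-j}}\cdot(P_n\circ R)\qquad(n\geq j).
\]
\textit{Fix a line on which each $P_n$ has degree $d^n$, and let $\omega_n$ be the normalized counting measure of the zeros of $P_n$ on this line. Then there is an atomic probability measure $\omega$ such that, in total variation,}
\[
\|\omega_n-\omega\|=O\big(n^{k(R)}(\lambda_1(R)/d)^n\big).
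\]
\textit{In particular, the factor $n^{k(R)}$ is absent unless $R$ is integrable.}
\medskip

Atomicity is \cite[Theorem D]{DGL}, and the phenomenon goes back to Sabot \cite{Sab}. Rates were found for the Lamplighter and Hanoi groups in \cite[Theorem A]{DGL}, and for the Basilica group in \cite{BDGL}; there $k=1,0,0$ respectively. We claim only an upper bound, but for every scheme and in total variation.

\medskip
We now outline the proofs. Theorems B and C both concern a nef class $\theta$ with $\theta^2=0$ and $f^*\theta=d\theta$. In Theorem C this class may a priori involve infinitely many blow-ups. The main case is $K\cdot\theta=0$. We show that this equality passes to the Galois closures of all iterates of $f$. If $\theta$ does not come from a fibration, these closures are therefore rational or ruled over an elliptic curve. The second possibility leads to the special groups. In the first, the Jordan property of the Cremona group allows us to lift $f$ to a map whose iterates are abelian covers. Their deck groups grow exponentially, and this forces an invariant fibration.

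We work in the space of classes of \cite{BFJ}, where nef eigenclasses and their intersection with the canonical class already appear. Galois closures of small genus play a comparable role in Pakovich's work in one variable \cite{Pak}. The use of logarithmic canonical classes in \S\ref{ss:positive} is familiar for holomorphic endomorphisms \cite{Nak}. The action on valuations in \S\ref{ss:rational} follows an idea of Favre and Jonsson \cite{FJ07}, developed for skew products by Birkett \cite{Bir}.

\section{Background on classes and fibrations}

Surfaces are smooth, connected and projective over $\C$. We use their classification, Zariski decomposition and Kodaira's theory of elliptic fibrations as in \cite{BHPV}.

\subsection{Classes on all models}

The facts in this subsection are in \cite[\S\S1--3]{BFJ}. A \textbf{model} of $X$ is a surface with a birational map to $X$. A \textbf{class} $\theta$ is a family $\theta_Y\in N^1(Y)_\R$, indexed by the models and compatible with pushforward. It is \textbf{Cartier}, determined on $Y$, if $\theta_{Y'}$ is the pullback of $\theta_Y$ for all $Y'$ above $Y$. We identify $N^1(Y)_\R$ with the classes determined on $Y$. Every class has an expansion
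\[
\theta=\theta_Y-\sum_p m_pE_p .
\]
Here $p$ runs over the points of $Y$ and the infinitely near points, and $E_p$ is the total transform of the exceptional curve of $p$. The $E_p$ have square $-1$ and are orthogonal to each other and to $N^1(Y)$. The classes with $\sum m_p^2<\infty$ form a Hilbert space $\mathrm L^2$, on which the intersection form has signature $(1,\infty)$.

Fix an ample class $H$ and put $\cC=\{\alpha\in\mathrm L^2:\alpha^2\geq0,\ \alpha\cdot H>0\}$. By the Hodge index theorem, two elements of $\cC$ have positive intersection unless they are proportional and of square zero. Moreover,
\begin{equation}\label{eq:hodge}
(\alpha\cdot\gamma)\,\beta^2\leq2(\alpha\cdot\beta)(\beta\cdot\gamma)\qquad(\alpha,\beta,\gamma\in\cC).
\end{equation}
A class is \textbf{nef} if every $\theta_Y$ is nef. A non-zero nef class lies in $\cC$ and has $m_p\geq0$. The nef classes with $\theta\cdot H=1$ form a weakly compact set. We call a class \textbf{isotropic} if it is non-zero, nef and of square zero.

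A dominant rational map $\pi\colon X'\dra X$ of surfaces induces bounded adjoint operators $\pi^*,\pi_*$ between the spaces $\mathrm L^2$. They are functorial, they preserve nef classes and integral Cartier classes, and $\pi_*\pi^*$ is multiplication by the topological degree. From now on $f^*$ denotes this operator. We have $\deg f^n=H\cdot f^{n*}H$. By \eqref{eq:hodge}, replacing either copy of $H$ by a nef class of positive square changes this sequence by a bounded factor. In particular $\deg f^{n+1}\asymp\deg f^n$, and $\deg f'^n\asymp\deg f^n$ whenever $\pi\circ f'=f\circ\pi$.

\subsection{Fibre classes}

A \textbf{fibration} is a dominant rational map $\varphi\colon X\dra B$ to a smooth curve such that $\C(B)$ is algebraically closed in $\C(X)$. Its class $F$ is the class of a fibre on a model where $\varphi$ is regular. A \textbf{fibre class} is a positive multiple of such an $F$. If $u$ is a non-constant rational function and $u\circ f$ is algebraic over $\C(u)$, then $f$ preserves the fibration given by the algebraic closure of $\C(u)$ in $\C(X)$.

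Let $\theta$ be an isotropic class determined on $Y$. An irreducible curve $C\subset Y$ is \textbf{null} if $\theta\cdot C=0$. For a generically finite morphism $q\colon Y'\to Y$, a curve is null for $q^*\theta$ exactly when its image is a point or a null curve.

\begin{lem}\label{lem:fibre}
The following properties hold.
\begin{enumerate}
\item[(i)] A fibration of class $F$ semi-conjugates $f$ to a map of degree $d$ if and only if $f^*F=dF$.
\item[(ii)] An isotropic class determined on $Y$ with infinitely many null curves on $Y$ is a fibre class.
\item[(iii)] An isotropic class $\theta$ is a fibre class if and only if $\pi^*\theta$ is.
\item[(iv)] An integral isotropic class determined on a minimal surface of Kodaira dimension $0$ is a fibre class.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $f^*F=dF$, then $f^*F\cdot F=0$. So $\varphi\circ f$ is constant on the general fibres of $\varphi$, and equals $g\circ\varphi$ with $\deg g=d$. The converse is clear.

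(ii) Distinct null curves make non-acute angles in the negative definite space $\theta^\perp/\R\theta$, formed in $N^1(Y)_\R$. This space has finite dimension, so all but finitely many null curves have class in $\R\theta$. These curves are pairwise disjoint. By \cite[Theorem 2.1]{Tot}, three pairwise disjoint connected effective divisors with proportional classes are rational multiples of fibres of a fibration.

(iii) One direction is Stein factorization. If $\pi^*\theta$ is a fibre class, then $\theta$ is Cartier because $\pi_*\pi^*\theta$ is. The images of the general fibres are null, so (ii) applies.

(iv) This is classical for K3 and abelian surfaces. The other cases follow from (iii).
\end{proof}

\subsection{Adjoint classes}

\begin{lem}\label{lem:mmp}
Let a finite group $D$ act on a rational surface $Y$, and let $\beta\in N^1(Y)_\R$ be a nef invariant class such that $K_Y+\beta$ is not pseudoeffective. Then there are an equivariant birational morphism $Y\to Y_0$ and a line bundle $N$ on $Y_0$ with $\beta\cdot N<9$, of one of two kinds:
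\begin{enumerate}
\item[(i)] $Y_0$ is a del Pezzo surface of invariant Picard number one, and $N=-K_{Y_0}$;
\item[(ii)] $N$ is the pullback of $-K_{\bP^1}$ by an equivariant conic bundle $Y_0\to\bP^1$.
\end{enumerate}
In both cases $N$ is nef and $D$-linearized, and $h^0(N)\geq2$.
\end{lem}

\begin{proof}
By the equivariant cone theorem \cite[\S2.2]{KM}, $K_Y+\beta$ is negative on a $K_Y$-negative extremal ray of the invariant cone of curves. If its contraction is birational, the hypotheses hold on the image for the pushforward of $\beta$, and we repeat. At the end, either $(K_{Y_0}+\beta)\cdot(-K_{Y_0})<0$ on a surface as in (i), where $K_{Y_0}^2\leq9$, or $\beta\cdot F<2$ for the fibre $F$ of a conic bundle.
\end{proof}

\begin{lem}\label{lem:adjoint}
Let $L$ be an integral isotropic Cartier class which is not a fibre class. Then $L$ is determined on a model $Y$ for which $K_Y+3L$ is nef. Every birational self-map fixing $L$ is an automorphism of $Y$.
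\end{lem}

\begin{proof}
Among the models determining $L$, choose $Y$ of least Picard number. If $K_Y+3L$ is not nef, it is negative on an extremal rational curve $C$ with $0<-K_Y\cdot C\leq3$. Then $L\cdot C=0$. The curve $C$ is a $(-1)$-curve, a fibre of a ruling, or a line in $\bP^2$, and each case contradicts our assumptions.

Resolve a birational map fixing $L$ by $p,q\colon Y'\to Y$. Both $p^*(K_Y+3L)$ and $q^*(K_Y+3L)$ are the positive part of $K_{Y'}+3L$. The negative parts also agree, so $p$ and $q$ contract the same curves.
\end{proof}

\section{The canonical degree and a tower of covers}

\subsection{Behaviour under covers}

Following \cite{BFJ}, define the \textbf{canonical degree} of a nef class by
\[
K\cdot\theta:=\sup_{Y}K_{Y}\cdot\theta_{Y}=K_{Y_0}\cdot\theta_{Y_0}+\sum_pm_p\ \in\ \R\cup\{+\infty\},
\]
where the expansion is taken over any model $Y_0$. The last expression is a continuous linear form on the Banach space $\ell^1$ of classes with $\sum|m_p|<\infty$.

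Let $\pi\colon X'\dra X$ be dominant, of topological degree $e$. For a model $Y$ of $X$, let $B_Y$ be the sum of the curves of $Y$ whose valuations ramify in $\C(X')$. Represent $\pi$ by a morphism $q\colon Y'\to Y$, with ramification divisor $\mathrm{Ram}(q)$, and put $\Delta_Y=q_*\mathrm{Ram}(q)/e$. Then
\begin{equation}\label{eq:branch}
q_*K_{Y'}=e(K_Y+\Delta_Y),\qquad B_Y/e\leq\Delta_Y\leq B_Y .
\end{equation}

\begin{lem}\label{lem:hurwitz}
The following properties hold.
\begin{enumerate}
\item[(i)] $K\cdot\pi_*\beta\leq K\cdot\beta$ for every nef class $\beta$ on $X'$.
\item[(ii)] If $\theta$ is nef and $K\cdot\theta<\infty$, then $K\cdot\pi^*\theta\geq e\,K\cdot\theta$. Equality holds if and only if $B_Y\cdot\theta_Y\to0$ along the directed set of models.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), we have $K_Y\cdot(\pi_*\beta)_Y=q^*K_Y\cdot\beta_{Y'}\leq K_{Y'}\cdot\beta_{Y'}$.

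For (ii), expand the classes $\pi^*E_p$ over a fixed model of $X'$. They are bounded in $\mathrm L^2$ and have integer coefficients, so they are bounded in $\ell^1$. Since $\sum m_p<\infty$, it follows that $\pi^*\theta_Y\to\pi^*\theta$ in $\ell^1$. Therefore
\[
K\cdot\pi^*\theta=\lim_YK_{Y'}\cdot q^*\theta_Y=e\,K\cdot\theta+e\lim_Y\Delta_Y\cdot\theta_Y ,
\]
and we conclude by \eqref{eq:branch}.
\end{proof}

When equality holds, we say that the extension $\C(X')/\C(X)$ is \textbf{$\theta$-unramified}. By the criterion in (ii), this property passes to subextensions, conjugates and composita. If $\theta$ is isotropic and determined on $Y$, it says that every component of $B_Y$ is null.

\subsection{Classes of non-positive canonical degree}

The next proof is a version of the classical Noether inequality.

\begin{prop}\label{prop:types}
Let $\theta$ be an isotropic class on $X$ with $K\cdot\theta\leq0$ which is not a fibre class. Then $K\cdot\theta=0$, and one of the following holds.
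\begin{enumerate}
\item[(i)] $X$ is rational.
\item[(ii)] $X$ has Kodaira dimension $0$, and $\theta$ is determined on its minimal model.
\item[(iii)] $\theta$ is a positive multiple of $-K_Y$ for a model $Y$ which is a $\bP^1$-bundle over an elliptic curve.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $X$ has a model $Y$ with $K_Y$ nef. Then all $m_p$ vanish and $K_Y\cdot\theta=0$. If $K_Y$ were numerically non-zero, it would be proportional to $\theta$, and $\theta$ would be a multiple of the class of the canonical fibration. So we are in case (ii).

Otherwise, let $F$ be the class of any fibration by rational curves, with base of genus $g$. Put $\varepsilon=\theta\cdot F>0$, and expand $\theta$ over a $\bP^1$-bundle $Y$ with fibre $F$. The multiplicities $m_p$ do not increase when one passes to infinitely near points, and only finitely many exceed $\varepsilon/2$. An elementary transformation at $p\in Y$ replaces $m_p$ by $\varepsilon-m_p$ and keeps the others. So we may assume that $m_p\leq\varepsilon/2$ for all $p$. Write $\theta_Y=-\frac\varepsilon2K_Y+bF$. Then
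\[
0\leq\theta_Y^2=2(1-g)\varepsilon^2+2b\varepsilon=\sum m_p^2\leq\frac\varepsilon2\sum m_p ,
\]
and hence
\begin{equation}\label{eq:noether}
K\cdot\theta=-4(1-g)\varepsilon-2b+\sum m_p\ \geq\ 2b\ \geq\ (2g-2)\,\theta\cdot F .
\end{equation}
If $g\geq1$, this forces $g=1$ and $b=0=K\cdot\theta$. Then all $m_p$ vanish, and we are in case (iii).

It remains to exclude that $X$ is rational and $K\cdot\theta=-c<0$. Given $t>0$, choose $Y$ with $t\theta_Y^2<c$. Then $(K_Y+t\theta_Y)\cdot\theta_Y<0$, so $K_Y+t\theta_Y$ is not pseudoeffective. Apply Lemma \ref{lem:mmp} with $D$ trivial. Taking either a pencil of lines in $Y_0=\bP^2$ or the conic bundle, we get a fibration by rational curves with $2t\,\theta\cdot F<9$. By \eqref{eq:noether}, $c<9/t$. This is absurd for large $t$.
\end{proof}

A special group contains no complete curve. Indeed, its extension class would vanish on the normalization of such a curve, whereas pullback from $E$ has finite kernel on $\Pic^0$ and is injective on $H^1(\mathcal O)$. Thus the only null curves of the isotropic class $\partial W$ are the components of $\partial W$. In particular, $\partial W$ is not a fibre class.

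\begin{lem}\label{lem:special}
In case {\rm(iii)} of Proposition \ref{prop:types}, we have $Y=\overline W$ for a special group $W$, and $\theta$ is a multiple of $\partial W$. Every dominant rational self-map $h$ of $Y$ with $h^*\theta\in\R\theta$ restricts to an affine map of $W$.
\end{lem}

\begin{proof}
We use the classification of $\bP^1$-bundles over an elliptic curve \cite[V.2]{Har}. Since $-K_Y$ is nef, no section has negative square. The indecomposable bundle of odd degree, and $\bP(\mathcal O\oplus M)$ with $M$ torsion, carry elliptic fibrations of class proportional to $-K_Y$. There remain $\bP(\mathcal O\oplus M)$ with $M\in\Pic^0$ of infinite order, and the indecomposable bundle of degree zero. These are the surfaces $\overline W$, by \cite[Chapter VII]{Ser59}.

Resolve $h$ by morphisms $p,q\colon Y'\to Y$, with $p$ birational. Each component of $q^*\partial W$ is null, so it lies in $p^{-1}(\partial W)$ or is contracted by $p$ to a point of $W$. Let $Z$ be the part of $q^*\partial W$ of the second kind. It is disjoint from the rest, so $Z^2=Z\cdot q^*\partial W=0$. As $Z$ is exceptional, $Z=0$. Hence $q$ maps $p^{-1}(W)$ into $W$. Since $W$ contains no complete curve, $h$ is a morphism $W\to W$.

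The level curves of a non-constant regular function on $W$ would be null, so $\mathcal O(W)=\C$. By \cite[Lemma 1.5]{Bri}, a morphism from such a group to a connected algebraic group is a homomorphism as soon as it respects the identity elements. So $h$ is affine.
\end{proof}

\subsection{The tower}

We say that $f$ has \textbf{abelian iterates} if every extension $\C(X)/f^{n*}\C(X)$ is Galois with abelian group. These groups $D_1\subset D_2\subset\cdots$ consist of birational maps of $X$, and $|D_n|=\delta^n$. The group $D_n$ fixes every class of the form $f^{n*}\alpha$.

\begin{prop}\label{prop:tower}
Suppose that $\delta\geq2$. Let $\theta$ be an isotropic class with $f^*\theta=d\theta$ and $K\cdot\theta\leq0$ which is not a fibre class. If $\theta$ is Cartier, assume that it is proportional to an integral class. Then one of the following holds.
\begin{enumerate}
\item[(i)] $f$ and $\theta$ are as in Theorem B\,{\rm(ii)}.
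\item[(ii)] There are dominant rational maps $\pi\colon\bP^2\dra X$ and $f'\colon\bP^2\dra\bP^2$ such that $\pi\circ f'=f\circ\pi$ and $f'$ has abelian iterates.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:types}, $K\cdot\theta=0$. Let $\bK=\C(X)$, and extend $f^*$ to an automorphism $\sigma$ of an algebraic closure $\overline\bK$. A finite extension $\bL$ of $\bK$ corresponds to a map $\pi_\bL\colon X_\bL\dra X$, and it is $\theta$-unramified exactly when $K\cdot\pi_\bL^*\theta=0$. The union $\bM$ of these extensions is Galois over $\bK$. Put $G=\Gal(\bM/\bK)$.

\smallskip
\textbf{Claim 1}: $\sigma(\bM)=\bM$.

The extension $\sigma^{-1}\bL/\bK$ corresponds to $f\circ\pi_\bL$, which pulls $\theta$ back to $d\,\pi_\bL^*\theta$. So $\bL\subset\bM$ if and only if $\sigma^{-1}\bL\subset\bM$. This gives $\sigma^{-1}\bM\subset\bM$. Applied to $\bL=\bK(\sigma x)$ with $x\in\bM$, it gives the other inclusion.

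\smallskip
\textbf{Claim 2}: There is an integer $N$ such that every finite quotient of $G$ has a normal abelian subgroup with at most three generators and with index dividing $N$.

Let $\bL\subset\bM$ be finite over $\bK$. By Lemma \ref{lem:fibre}\,(iii), Proposition \ref{prop:types} applies to $\pi_\bL^*\theta$. In its case (ii), $\theta$ would be Cartier, hence proportional to an integral class, hence a fibre class by Lemma \ref{lem:fibre}. So $X_\bL$ is rational or birational to a special group.

Suppose that every $X_\bL$ is rational. Then the finite quotients of $G$ embed in the plane Cremona group. By \cite[Theorem 5.3]{Ser09}, every finite subgroup of this group has a normal abelian subgroup of rank at most two whose index divides an absolute constant.

Otherwise, choose $\bL$ Galois over $\bK$ with $X_\bL$ irrational, so that $\bL=\C(W)$. The finite subextensions of $\bM/\bL$ are branched only along null curves, so they are \'etale over $W$. The group $\pi_1(W)$ is abelian with at most three generators, and we take $N=[\bL:\bK]$. The claim is proved.

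\smallskip
Let $A\subset G$ be the closed subgroup generated by the $N$-th powers. By Claim 2, it is normal and abelian, of index at most $N^4$. By Claim 1, $\gamma\mapsto\sigma^{-1}\gamma\sigma$ is a continuous endomorphism of $G$, and so it maps $A$ into $A$. Hence the fixed field $\bK'$ of $A$ satisfies $\sigma\bK'\subset\bK'$. This defines a lift $f'$ of $f$ to $X_{\bK'}$. Applying $\sigma^n$ to $\bM/\bK'$, we see that $\bM/\sigma^n\bK'$ is abelian. So is its subextension $\bK'/\sigma^n\bK'$.

If $X_{\bK'}$ is rational, we are in case (ii). Otherwise $\bK'=\C(W)$ for a special group $W$. By Lemma \ref{lem:special}, both $f'$ and $\Gamma=\Gal(\bK'/\bK)$ act by affine maps. Affine maps preserve the projection $W\to E$, so we are in case (i).
\end{proof}

\section{Integrability: the numerical criterion}

\subsection{Classes of positive canonical degree}\label{ss:positive}

\begin{prop}\label{prop:positive}
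Suppose that $\delta\geq2$. An integral isotropic Cartier class $L$ with $f^*L=dL$ and $K\cdot L>0$ is a fibre class.
\end{prop}

\begin{proof}
Since $f_*L=(\delta/d)L$ and $f_*$ preserves integral classes, $\delta/d$ is a positive integer. Lemma \ref{lem:hurwitz}\,(ii) gives $d\geq\delta$. Hence $d=\delta$, $f_*L=L$, and all iterates of $f$ are $L$-unramified.

Suppose that $L$ is not a fibre class. Take a model $Y_0$ as in Lemma \ref{lem:adjoint} and put $N=K_{Y_0}+3L$. There are finitely many null curves. After blowing up, we get a model $Y$ on which their sum $Z$ has simple normal crossings.

\smallskip
\textbf{Claim 1}: $K_Y+Z$ is pseudoeffective, and its positive part $P$ satisfies $P\cdot L>0$.

Resolve $f^n$ by $p,q\colon Y'\to Y$, with $p$ birational. The class $N_n=\delta^{-n}q_*p^*N$ is nef, and $N_n\cdot L=N\cdot L=K\cdot L$. In the pseudoeffective order, $p^*N\leq K_{Y'}+3p^*L$. The branch curves of $q$ are null, so \eqref{eq:branch} gives
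\[
N_n\leq K_Y+Z+3\delta^{-n}L .
\]
Thus the $N_n$ are bounded. A limit point $N_\infty$ is nef and satisfies $N_\infty\leq K_Y+Z$, hence $N_\infty\leq P$. So $P\cdot L\geq K\cdot L>0$.

\smallskip
By the theorem of Kawamata and Fujita \cite{Fuj}, the positive part of a pseudoeffective divisor $K_Y+Z$, with $Z$ reduced, is semiample. For $m$ sufficiently divisible, the space $V=H^0(m(K_Y+Z))$ therefore defines a morphism $\varphi\colon Y\to B$ with connected fibres onto a normal variety, and $\dim V\geq2$. The pullback of a logarithmic pluriform is logarithmic, and curves mapped into $Z$ are null. So $f^*$ is an injective endomorphism of $V$, and $\varphi\circ f=g\circ\varphi$ for an automorphism $g$ of $B$.

As $\delta\geq2$, $B$ is a curve. The fibre $F$ is proportional to $P$, so $L\cdot F>0$ and $(K_Y+Z)\cdot F=0$. Either $F$ is rational and $Z\cdot F=2$, or $F$ has genus one and $Z$ is vertical.

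\smallskip
\textbf{Claim 2}: $g$ has finite order.

Suppose not. We will show that $\dim V\leq1$, a contradiction. Recall that a curve with an automorphism of infinite order is either elliptic with no periodic point, or rational with at most two.

Assume first that $F$ is rational. The map $f$ sends horizontal null curves to horizontal null curves. After passing to an iterate, it preserves one of them, $S$, and induces on it an automorphism $g_S$ of infinite order. The residue along $S$ sends $V$ to $m$-differentials on $S$ with poles of order at most $m$. It is injective, because $m(K_Y+Z)$ has degree zero on the general fibre, which meets $S$. If $r$ is the ramification index of $f$ along $S$, then $\Res f^*\eta=r^mg_S^*\Res\eta$. So the poles of all the residues form a finite $g_S$-invariant set $\Sigma$. Then $\deg(K_S+\Sigma)\leq0$, and $\dim V\leq1$.

Assume now that $F$ has genus one. Let $Y_1\to B$ be the relatively minimal model, and let $\Sigma$ be the set of periodic points of $g$, enlarged to two points if $B=\bP^1$. For $b\notin\Sigma$, choose $n$ such that the fibre $F'$ of $Y$ over $g^n(b)$ is smooth. On some model there is a curve $C$ over $b$ which $f^n$ maps onto $F'$. It is not null and has positive genus. Since $F'$ is not a branch curve of $f^n$, the curve $C$ has multiplicity one in its fibre. By Kodaira's list, $C$ is the whole fibre of $Y_1$ over $b$, and this fibre is smooth.

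So $Y_1$ is smooth over $B\setminus\Sigma$, and the forms in $V$ are regular there. The universal cover of $B\setminus\Sigma$ is $\C$, so the period map is constant. If $B$ is elliptic, then $K_{Y_1}$ is numerically trivial and $\dim V\leq1$. If $B=\bP^1$ and $\Sigma=\{0,\infty\}$, a base change $t\mapsto t^a$ gives a semistable relatively minimal fibration $Y_2\to\bP^1$. It is smooth because its $j$-invariant is constant. Then $V$ embeds in $H^0(m(K_{Y_2}+F_0+F_\infty))$, and this divisor is numerically trivial. The claim is proved.

\smallskip
An iterate of $f$ now acts on the geometric generic fibre, a curve of genus at most one, with degree at least $2$. It has infinitely many periodic points. Each gives a horizontal curve $C$ on which some $f^n$ is the identity. Then $d^nL\cdot C=L\cdot C$, so $C$ is null. This contradicts Lemma \ref{lem:fibre}\,(ii).
\end{proof}

\subsection{Proof of the criterion}

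\begin{proof}[Proof of Theorem B]
Resolve $f$ by $p,q\colon X'\to X$, with $p$ birational. The hypothesis says that $q^*L=d\,p^*L+Z$ numerically, where $Z$ is $p$-exceptional. Taking squares gives $Z^2=0$, so $Z=0$. Thus $f^*L=dL$ holds in $\mathrm L^2$.

If $L$ is a fibre class, Lemma \ref{lem:fibre}\,(i) gives assertion (i). Suppose it is not. Then $K\cdot L\leq0$ by Proposition \ref{prop:positive}, and we only have to exclude case (ii) of Proposition \ref{prop:tower}.

In that case the infinite abelian torsion group $D=\bigcup D_n$ fixes $\pi^*L$. By Lemma \ref{lem:adjoint}, it acts by automorphisms on a rational surface $Y$ determining $\pi^*L$. Its image in $\mathrm{GL}(\Pic Y)$ is a torsion group, hence finite. The kernel fixes an ample bundle, so it lies in a linear algebraic group of automorphisms. Its Zariski closure is commutative with infinitely many torsion points, and therefore contains $\Gm$.

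A rational surface with a non-trivial $\Gm$-action has a finitely generated Cox ring \cite{HS}, so its nef divisors are semiample \cite{HK}. Hence $\pi^*L$ is a fibre class, contrary to Lemma \ref{lem:fibre}\,(iii).
\end{proof}

\begin{proof}[Proof of Theorem A]
If $R$ is integrable, take for $L$ the class of an invariant fibration, as in \cite{DGL}. Conversely, suppose that $L$ exists. If $\delta\geq2$, apply Theorem B.

Let $\delta=1$. As above, $R^*L=dL$ in $\mathrm L^2$, and $d=1$ because $R_*L=L/d$. By \cite[Theorem 3.2]{BFJ} there is a nef class $\theta\neq0$ with $R^*\theta=\lambda_1\theta$. Then $L\cdot\theta=\lambda_1L\cdot\theta$. If $L\cdot\theta=0$, the two classes are proportional. In either case $\lambda_1=1$.

By \cite[Theorem 0.2]{DF}, either $R$ preserves a fibration, or some $R^n$ is an automorphism of a model $Y$ acting trivially on $N^1(Y)$. In the second case take $H$ very ample on $Y$ and put $P=\sum_{i<n}R^{i*}H$. Then $R^*P=P$. Since the surface is rational, $R^*$ acts linearly on $H^0(P)$, and an invariant plane gives an invariant pencil.
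\end{proof}

\begin{example}\label{ex:special}
Let $W$ be special. The surface $W/\{\pm1\}$ is rational, since it is fibred in rational curves over $\bP^1$. Multiplication by an integer $m\geq2$ induces a map $f$ on it. The image $L$ of $\partial W$ is isotropic and is not a fibre class. It satisfies $f^*L=dL$, where $(d,\delta)=(1,m^2)$ for $\Ga$ and $(d,\delta)=(m,m^3)$ for $\Gm$. A fibration with $f^*F=dF$ would give $\delta\,L\cdot F=d^2L\cdot F$, so $L$ would be proportional to $F$. Hence $f$ is not semi-conjugate to any map of degree $d$ on a curve.
\end{example}

\section{Integrability: the degree criterion}

In this section $\lambda_1^2=\delta\geq2$. Put
\[
T=\delta^{-1/2}f^*,\qquad T^*=\delta^{-1/2}f_*,\qquad a_n=H\cdot T^nH=\deg f^n/\lambda_1^n .
\]
The operator $T$ preserves the intersection form, $T^*T$ is the identity, and $a_n=e^{o(n)}$. We will prove the following statement.

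\begin{thm}\label{thm:parabolic}
If $(a_n)$ is unbounded, then $f$ preserves a unique fibration. Its fibres have genus at most one, and the map on the base has degree $\lambda_1$.
\end{thm}

\subsection{The eigenclass}

\begin{lem}\label{lem:eigen}
If $(a_n)$ is unbounded, there is an isotropic class $\theta$ with the following properties.
\begin{enumerate}
\item[(i)] $T\theta=\theta$ and $K\cdot\theta\leq0$.
\item[(ii)] Every eigenvector of $T$ in $\cC$ is proportional to $\theta$.
\item[(iii)] If $\theta$ is Cartier, it is proportional to an integral class.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:hodge}, a class of positive square fixed by $T^2$ would make $(a_{2n})$ bounded, and hence $(a_n)$. So there is no such class.

For $0<s<1$ put $c(s)=\sum s^na_n$ and $\theta_s=c(s)^{-1}\sum s^nT^{*n}H$. This class is nef, $\theta_s\cdot H=1$, and $sT^*\theta_s=\theta_s-H/c(s)$. By Lemma \ref{lem:hurwitz}\,(i), on every model,
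\[
K_Y\cdot\theta_s\leq c(s)^{-1}\sum_n\delta^{-n/2}|K\cdot H| .
\]
As $s\to1$ we have $c(s)\to\infty$. So a weak limit point $\theta$ is nef and non-zero, with $T^*\theta=\theta$ and $K\cdot\theta\leq0$.

The class $T\theta-\theta$ has square zero and is orthogonal to $\theta$. If $\theta^2>0$ it vanishes, which we have excluded. So $\theta^2=0=\theta\cdot T\theta$, and $T\theta$ is a multiple of $\theta$. Applying $T^*$ gives $T\theta=\theta$.

Let $\alpha\in\cC$ be an eigenvector not proportional to $\theta$. Since $T\alpha\cdot\theta=\alpha\cdot\theta>0$, its eigenvalue is $1$. Then $\alpha+\theta$ is a fixed class of positive square. This proves (ii).

Suppose that $\theta$ is determined on $Y$. The space $\{\alpha\in N^1(Y)_\R:f^{2*}\alpha=\delta\alpha\}$ is defined over $\Q$, contains $\theta$, and is negative semi-definite. By the Hodge index theorem its radical is $\R\theta$. So this line is rational.
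\end{proof}

\subsection{Maps with abelian iterates}

\begin{prop}\label{prop:abelian}
Let $f\colon\bP^2\dra\bP^2$ have abelian iterates, with $\lambda_1^2=\delta\geq2$ and $(a_n)$ unbounded. Then $f$ preserves a fibration.
\end{prop}

\begin{proof}
Suppose that it does not. Then $w$ and $w\circ f$ are algebraically independent for every non-constant $w\in\bK=\C(\bP^2)$. Let $H$ be the class of a line, and let $\deg w$ be the degree of the polar divisor of $w$. Let $\sigma$ be an automorphism of $\overline\bK$ extending $f^*$. Constants $C$ below do not depend on $n$.

\smallskip
\textbf{Claim 1}: $D_n$ has a non-constant eigenfunction $u\in\bK$ with $\deg u\leq18a_n^2$.

The class $\beta=T^nH$ is nef and $D_n$-invariant, with $\beta^2=1$ and $\beta\cdot H=a_n$. Choose a model $Y$ above $\bP^2$ which determines $\beta$ and on which $D_n$ acts regularly. We have $(K_Y+\beta/a_n)\cdot H=-2$. So Lemma \ref{lem:mmp} gives a bundle $N$ with $\beta\cdot N<9a_n$, and \eqref{eq:hodge} yields $N\cdot H\leq18a_n^2$. As $D_n$ is abelian, $H^0(N)$ contains two independent eigenvectors. Let $u$ be their ratio.

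\smallskip
Put $u_i=\sigma^iu$. Since $u^{\delta^n}\in\sigma^n\bK$, the same holds for each $u_i$. So all the $u_i$ are eigenfunctions of $D_n$.

\smallskip
\textbf{Claim 2}: For large $n$ there are a non-zero $\C$-derivation $\xi$ of $\overline\bK$ and integers $k_i$ with $\xi u_i=k_iu_i$ for $0\leq i\leq3$.

The map $\Psi=(u_0,\dots,u_3)$ is generically finite, of some degree $e$, onto a closed surface $S\subset\Gm^4$. By Claim 1, $e\deg S\leq Ca_n^4$. The four characters send $D_n$ to the stabilizer
\[
G_S=\bigcap_{s\in S}s^{-1}S\subset\Gm^4,
\]
with kernel of order at most $e$. The surface $S$, and hence $G_S$, is cut out by polynomials of degree at most $\deg S$. If $G_S$ is finite, B\'ezout's theorem gives
\[
\delta^n=|D_n|\leq e(\deg S)^4\leq Ca_n^{16}.
\]
This fails for large $n$. So $G_S$ contains a one-parameter subgroup. Its generator is a derivation of $\C(S)$ of the required form, and it extends to $\overline\bK$.

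\smallskip
Fix such an $n$. A derivation of $\overline\bK$ is determined by its values on $u_0,u_1$, so $(k_0,k_1)\neq0$. The derivation $\xi'=\sigma^{-1}\xi\sigma$ satisfies $\xi'u_i=k_{i+1}u_i$ for $0\leq i\leq2$. Suppose that $(k_1,k_2)$ is a multiple of $(k_0,k_1)$. Then $\xi'$ is a multiple of $\xi$, so $\xi$ kills both $w=u_0^{k_1}u_1^{-k_0}$ and $\sigma w$. This is impossible, since they are algebraically independent.

Hence $\xi$ and $\xi'$ span all derivations. They both kill some monomial $u_0^{j_0}u_1^{j_1}u_2^{j_2}$ with $j_2\neq0$, which is therefore constant. So the plane $\Lambda$ spanned by $u_0,u_1$ in $(\bK^*/\C^*)\otimes\Q$ is $\sigma$-invariant.

The function $\deg$ extends to a norm on $\Lambda\otimes\R$, and the nef class $P=u_0^*[\infty]+u_1^*[\infty]$ has positive square. Therefore
\[
\|\sigma^j|_\Lambda\|\asymp\deg\sigma^ju_0+\deg\sigma^ju_1=H\cdot f^{j*}P\asymp a_j\lambda_1^j .
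\]
So $\sigma|_\Lambda$ has spectral radius $\lambda_1$, and it is not diagonalizable because $(a_j)$ is unbounded. It has a double eigenvalue, and hence an eigenvector in $\Lambda$. This gives a non-constant $w$ such that $\sigma w$ is algebraic over $\C(w)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parabolic}]
Take $\theta$ as in Lemma \ref{lem:eigen}. By assertion (ii) there, the class of any invariant fibration is proportional to $\theta$. This proves uniqueness.

Suppose that $\theta$ is not a fibre class, and apply Proposition \ref{prop:tower}. In its case (i), $f$ preserves a fibration, a contradiction. In its case (ii), the lift $f'$ has the same topological degree as $f$ and a comparable degree sequence. By Proposition \ref{prop:abelian} it preserves a fibration. By Lemma \ref{lem:eigen}\,(ii) for $f'$, the class of this fibration is proportional to $\pi^*\theta$. This contradicts Lemma \ref{lem:fibre}\,(iii).

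So $\theta$ is proportional to the class $F$ of a fibration. We have $f^*F=\lambda_1F$, and $K\cdot F\leq0$ bounds the genus by adjunction.
\end{proof}

\begin{example}
Let $E=\C/\Z[i]$. The quotient of $E\times E$ by the diagonal action of $i$ is a rational surface, on which $(x,y)\mapsto(2x,x+2y)$ induces a map with $\delta=16$ and $\deg f^n\asymp n^24^n$. Its invariant fibration is elliptic. By Lemma \ref{lem:eigen}\,(ii), every $L$ as in Theorem A has $K\cdot L=0$. So this integrable map does not satisfy the criterion of \cite{DGL} on any model.
\end{example}

\section{Degree growth along an invariant fibration}

We keep the notation $T,T^*,a_n$. The goal of this section is the following theorem.

\begin{thm}\label{thm:growth}
Let $\varphi\colon X\dra B$ be a fibration with fibres of genus at most one. Suppose that $\varphi\circ f=g\circ\varphi$, where $\deg g=d=\lambda_1\geq2$ and $\delta=d^2$. Then $a_n\asymp n^k$ with $k\in\{0,1,2\}$, and $k\leq1$ if the fibres are rational.
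\end{thm}

\subsection{An affine isometry}

Let $F$ be the class of $\varphi$. The space $\cE=F^\perp/\R F$ is a Hilbert space for $\|\alpha\|^2=-\alpha^2$. Both $T$ and $T^*$ fix $F$. They induce affine maps $T$ and $S$ of the affine space $\{\alpha:\alpha\cdot F=1\}/\R F$, and $ST$ is the identity. Their linear parts are an isometric embedding $U$ of $\cE$ and its adjoint $U^*$. Normalize $H$ by $H\cdot F=1$. Then
\begin{equation}\label{eq:displacement}
\|T^nH-H\|^2=2a_n-2H^2 .
\end{equation}

For $b\in B$, let $\cV_b\subset\cE$ be the closed span of the divisors lying over $b$, on all models where $\varphi$ is regular. The orthogonal sum $\cV=\bigoplus_b\cV_b$ contains all the $E_p$, so it has finite codimension. It is invariant under $U$ and $U^*$. After choosing an origin, $T$ and $S$ therefore split along $\cE=\cV^\perp\oplus\cV$. On the finite-dimensional factor $\cV^\perp$, the map $T$ is a Euclidean isometry. So this factor contributes to \eqref{eq:displacement} a term which is bounded or $\asymp n^2$.

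\begin{lem}\label{lem:wold}
If $S$ has a bounded orbit on $\cV$, then the contribution of $\cV$ to \eqref{eq:displacement} is bounded or $\asymp n$.
\end{lem}

\begin{proof}
A weak limit $x$ of Ces\`aro means of the orbit is fixed by $S$. The vector $w=Tx-x$ satisfies $U^*w=STx-Sx=0$. So the $U^jw$ are pairwise orthogonal, and $\|T^nx-x\|^2=n\|w\|^2$. Any other $T$-orbit stays at constant distance from that of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth} in genus one]
Expand the nef classes $\beta_n=T^{*n}H$ over the relatively minimal model $Y$, where $K_Y=cF$ numerically. By Lemma \ref{lem:hurwitz}\,(i),
\[
c+\sum_pm_p(\beta_n)=K\cdot\beta_n\leq d^{-n}K\cdot H .
\]
So $\sum m_p(\beta_n)^2$ is bounded. Also $0\leq\beta_n\cdot C\leq1$ for each of the finitely many components $C$ of singular fibres of $Y$. Thus the projection of $\beta_n-H$ to $\cV$ is bounded, and Lemma \ref{lem:wold} applies.
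\end{proof}

\subsection{Rational fibres}\label{ss:rational}

We will use the Berkovich hyperbolic space $\mathbb H$ over the completed field of Puiseux series in $t$ \cite[Chapters 2 and 9]{BR}. It is a metric tree. The disc $\{\ord(y-a)\geq s\}$ defines a point $x_{a,s}\in\mathbb H$, which is a valuation on rational functions of $y$, and $\dist(x_{a,s},x_{a,s'})=|s-s'|$. Let $\Phi$ be a rational function of degree $d\geq2$. It has the following properties.

\smallskip\noindent$\bullet$ $\Phi$ expands lengths at most by its local degree, which is at most $d$.

\smallskip\noindent$\bullet$ $\Phi$ maps the end of a ray going to a classical point $c$ affinely onto the end of a ray going to $\Phi(c)$.

\smallskip\noindent$\bullet$ The local degree is $1$ outside the convex hull of the critical points. This holds because the residue characteristic is zero \cite[Theorem D]{Fab}.

\begin{proof}[Proof of Theorem \ref{thm:growth} in genus zero]
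We work on $Y=B\times\bP^1$. Here $\cE=\cV$, with orthonormal basis $(E_p)$. Write $f^n(b,y)=(g^n(b),\Phi_n(b,y))$, and let $e_n$ be the degree of $\Phi_n$ in $b$. From $\Phi_{n+1}(b,y)=\Phi_1(g^n(b),\Phi_n(b,y))$ we get $e_{n+1}\leq d^ne_1+de_n$. Hence $a_n=O(n)$.

By Lemma \ref{lem:wold}, it remains to show that $a_n\geq\varepsilon n$ for some $\varepsilon>0$ when the orbits of $S$ are unbounded. We may replace $f$ by $f^2$. Then every exceptional point $b$ of $g$, that is, every point with finite backward orbit, satisfies $g^{-1}(b)=\{b\}$. Let $F_b$ be the fibre of $Y$ over $b$.

\smallskip
\textbf{Claim 1}: There is an exceptional point $b$ such that, for the valuations $\nu_n=d^{-n}\ord_{F_b}\circ f^{n*}$, the sums $\sum_p\nu_n(E_p)$ are unbounded.

Let $H_0$ be the class of $B\times\{y\}$. The vector $w=SH_0-H_0$ is Cartier, so it is a finite sum of vectors $w_b\in\cV_b$. We have $S^nH_0-H_0=\sum_{j<n}U^{*j}w$.

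Near the fibre over $b$, the map $f^j$ has degree $d^j\deg_b(g^j)$. So if $Z$ is a divisor over $g^j(b)$, the part of $f^{j*}Z$ over $b$ has square $d^j\deg_b(g^j)Z^2$. By duality,
\[
\|U^{*j}w_b\|^2\leq d^{-j}\deg_b(g^j)\,\|w_b\|^2 .
\]
The map $g$ has at most two totally ramified points. If three consecutive points of an orbit are totally ramified, the orbit is therefore exceptional. So the bound decays exponentially when $b$ is not exceptional.

It follows that the $\cV_b$-component of $S^nH_0-H_0$ is unbounded for some exceptional $b$. Up to sign, its coordinates are $H_0\cdot T^nE_p=\nu_n(E_p)$. They lie between $0$ and $\nu_n(F_b)=1$, and the claim follows.

\smallskip
Choose a B\"ottcher coordinate $t$ at $b$, so that $f(t,y)=(t^d,\Phi(t,y))$. Let $h\colon\mathbb H\to\mathbb H$ be $\Phi$ followed by the substitution $t\mapsto t^{1/d}$, which divides distances by $d$. Put $x_0=x_{0,0}$, $x_n=h^n(x_0)$ and $\ell_n=\dist(x_0,x_n)$. The point $x_n$ induces the valuation $\nu_n$.

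\smallskip
\textbf{Claim 2}: The sequence $(\ell_n)$ is unbounded.

Replacing $y$ by $1/y$ if necessary, we have $x_n=x_{a,\ell_n}$, where $a$ is a polynomial in $\tau=t^{1/N}$ and $N\ell_n\in\Z$. The map $(\tau,z)\mapsto(\tau^N,a(\tau)+z\tau^{N\ell_n})$ sends $\ord_\tau$ to $N\nu_n$, and its Jacobian has order $N-1+N\ell_n$. Near a general point of $\{\tau=0\}$ it lifts to any model $Y'$ above $Y$. So $\nu_n(K_{Y'}-K_Y)\leq1+\ell_n$. Taking the supremum over $Y'$ gives $\sum_p\nu_n(E_p)\leq1+\ell_n$.

\smallskip
\textbf{Claim 3}: There are a critical point $c$ of $\Phi$ and a number $\kappa>0$ such that the ray $(r_s)_{s\geq0}$ from $x_0$ to $c$ satisfies $h(r_s)=r_{s+\kappa}$ for large $s$.

Let $\Sigma$ be the union of the finitely many rays from $x_0$ to the critical points. The map $h$ is $1$-Lipschitz, and it is $(1/d)$-Lipschitz on segments outside $\Sigma$. With $C=\ell_1$, we get $\dist(x_n,x_{n+1})\leq C$ and
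\[
\ell_n-C\leq\ell_{n+1}\leq C+\dist(h(x_0),h(x_n))\leq C+\ell_n-(1-1/d)\dist(x_n,\Sigma).
\]
Hence $\dist(x_n,\Sigma)\leq4C$.

Call $n$ a record if $\ell_n>\ell_j$ for all $j<n$. By Claim 2, some ray $(r_s)$ of $\Sigma$ passes within $4C$ of $x_n$ for infinitely many records $n$. So $\dist(r_s,h(r_s))\leq9C$ for arbitrarily large $s$. Since $h$ maps the end of this ray affinely onto the end of a ray, there are $s_0$ and $\kappa\in\R$ with $h(r_s)=r_{s+\kappa}$ for $s\geq s_0$.

If $\kappa=0$, then $h$ has a fixed point, contrary to Claim 2. If $\kappa<0$, fix $j$ with $j|\kappa|>8C$. For a large record $n$ as above, $x_{n-j}$ is within $4C$ of a point $r_s$ of the same ray, with $s$ large. Then
\[
\ell_n\leq s+j\kappa+4C\leq\ell_{n-j}+j\kappa+8C<\ell_{n-j},
\]
which is absurd. The claim is proved.

\smallskip
We may assume that $\ord c\geq0$, so that $r_s=x_{c,s}$. Since $\dist(x_n,r_{s_0+n\kappa})\leq s_0$, the function $y-c$ has valuation at least $n\kappa$ at $x_n$. The point $c$ is algebraic over $\C(B)$, so it is a branch of a horizontal curve $Z\subset Y$. A local equation of $Z$ in $\C[[t]][y]$ is the product of $y-c$ and a polynomial whose coefficients have non-negative order. So $\nu_n(Z)\geq n\kappa$, and
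\[
H_0\cdot f^{n*}Z\geq\ord_{F_b}(f^{n*}Z)\geq\kappa\,n\,d^n .
\]
The left side is $O(\deg f^n)$. This gives $a_n\geq\varepsilon n$.
\end{proof}

\begin{proof}[Proof of Theorem C]
If $\lambda_1^2>\delta$, then $k=0$ by the Main Theorem of \cite{BFJ}. If $\lambda_1=\delta=1$, then by \cite[Theorem 0.2]{DF} the degrees are bounded, or grow linearly with an invariant rational fibration, or grow quadratically with an invariant elliptic fibration. In the last two cases the fibration is unique. Finally, let $\lambda_1^2=\delta\geq2$. By \eqref{eq:hodge}, $a_n$ is bounded below by a positive constant. If $(a_n)$ is bounded, then $k=0$. Otherwise we apply Theorems \ref{thm:parabolic} and \ref{thm:growth}.
\end{proof}

\section{Convergence to the density of states}

\begin{proof}[Proof of Theorem D]
Put $G_n=P_{n+1}/P_n^d$. The powers of $Q$ cancel in the recursion, so $G_{n+1}=G_n\circ R$ for $n\geq j$. Hence $G_n$ is a quotient of coprime polynomials of degree $O(\deg R^n)$. Neither vanishes identically on the given line. The signed measure $d^{n+1}(\omega_{n+1}-\omega_n)$ is the divisor of $G_n$ on this line. By Theorem C,
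\[
\|\omega_{n+1}-\omega_n\|=O(d^{-n}\deg R^n)=O\big(n^{k(R)}(\lambda_1(R)/d)^n\big).
\]
Summing the tail shows that $\omega_n$ converges in total variation at the stated rate. The limit is a probability measure carried by the countable set of all the zeros.
\end{proof}

\end{document}
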